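\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}

\title[Smoothness of accessibility classes]{Smoothness of accessibility classes in any center dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Every accessibility class of a $C^{r+1}$ partially hyperbolic, $r$-bunched diffeomorphism is an injectively immersed $C^r$ manifold. The dimension of the classes is lower semicontinuous, and the classes of each dimension form a lamination. The center bundle may have any dimension and need not be integrable.\par
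This settles a conjecture of Wilkinson, up to a correction that we show to be necessary: the conclusion fails for $C^k$ diffeomorphisms, for every real $k<r+1$.
\end{abstract}
\maketitle

\section{Introduction}
Let $f$ be a partially hyperbolic diffeomorphism of a closed connected manifold $M$, with splitting $TM=E^s\oplus E^c\oplus E^u$ and strong foliations $W^s$, $W^u$. An {\em $su$-path} is a finite concatenation of arcs, called {\em legs}, each contained in a leaf of $W^s$ or $W^u$. The {\em accessibility class} $AC(x)$ is the set of endpoints of the $su$-paths that start at $x$, and $f$ is {\em accessible} if there is only one class.\par
If the two foliations were smooth, every class would be an immersed manifold, by Sussmann's orbit theorem \cite{sussmann}. In general they are only H\"older continuous. A priori, a class is then no more than a countable union of continuous images of cubes.\par
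When $\dim E^c=1$, a class is either open or a $C^1$ hypersurface, and the hypersurfaces form a compact lamination \cite{didier,hhu2008}. J. Rodriguez Hertz \cite{jana} used this lamination to show that proper partially hyperbolic sets of positive volume are not generic. When $\dim E^c=2$, the classes were first described by F. Rodriguez Hertz \cite{federico}, near certain toral automorphisms. J. Rodriguez Hertz and V\'asquez \cite{hv} then proved that with two-dimensional center they are always topological manifolds, and that they are $C^1$ if $f$ is also center bunched and dynamically coherent. See \cite{av,hs,lp} for related results in this dimension.\par
For larger center dimension, it was asked in \cite{hhu2007} whether the classes are manifolds, smooth under bunching, whose dimension varies semicontinuously; see also \cite{wilkinson2010}. The smooth part of the question was made precise as follows. Bunching is recalled in Definition \ref{def.bunching}.

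\begin{conjecture}[Wilkinson \cite{wilkinson2013}, see also \cite{hv}]\label{conjecture}
The accessibility classes of a $C^r$ partially hyperbolic, $r$-bunched diffeomorphism are injectively immersed $C^r$ submanifolds.
\end{conjecture}

We prove that this holds if $f$ has one more derivative.

\begin{theorem}\label{teo.main}
Let $r\geq1$ be an integer, and let $f$ be a $C^{r+1}$ partially hyperbolic, $r$-bunched diffeomorphism. Then:
\begin{enumerate}
\item every accessibility class is an injectively immersed $C^r$ submanifold of $M$;
\item $\dim AC_g(y)\geq\dim AC_f(x)$ whenever $y$ is close to $x$ and $g$ is a $C^2$ diffeomorphism that is $C^1$-close to $f$;
\item for each $d$, the set $M_d=\{x:\dim AC(x)=d\}$ is locally closed, and the classes in it are the leaves of a lamination with continuous tangent planes.
\end{enumerate}
\end{theorem}

No fraction of the extra derivative can be spared. In particular, Conjecture \ref{conjecture} is false if its regularity hypothesis is taken literally.

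\begin{theorem}\label{teo.sharp}
For every integer $r\geq1$ and every real $k\in(r,r+1)$, there is a $C^k$ partially hyperbolic, $r$-bunched diffeomorphism of $\T^5$ with an accessibility class that is not a $C^r$ submanifold.
\end{theorem}

The condition for $r=1$ is the center bunching of Burns and Wilkinson \cite{bw}. The classes of least dimension form a closed set, so we obtain:

\begin{corollary}
If a $C^2$ center bunched diffeomorphism is not accessible, it has a non-empty compact invariant lamination of positive codimension whose leaves are accessibility classes. If all the classes of a $C^2$ center bunched diffeomorphism are dense, they form a foliation of $M$ with $C^1$ leaves.
\end{corollary}

We do not settle the part of the question in \cite{hhu2007} that assumes no bunching:

\begin{question}
Are the accessibility classes of every partially hyperbolic diffeomorphism topological manifolds?
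\end{question}

However, the key step of our proof uses neither bunching nor regularity beyond $C^1$:

\begin{theorem}\label{teo.bounded}
Let $f$ be a partially hyperbolic diffeomorphism and $x\in M$. There are a neighborhood $U$ of $x$ and an integer $l$ with the following property. If two points of $AC(x)$ are joined by an $su$-path inside $U$, with any number of legs, then they are joined by an $su$-path with at most $l$ legs, each of length at most one.
\end{theorem}

We shall use it in the more complete form of Theorem \ref{teo.key}.

\subsection{Sketch of the proof}
Our starting point is the construction of the lamination in \cite[Proposition 6.2]{jana}, which has its origin in \cite{didier,hhu2008}. There one takes a patch of dimension $\dim M-1$ swept out by paths with two legs. If a further leg could leave the patch, the translates of the patch along it would sweep out one more dimension, and the class would be open. So a non-open class is locally trapped in one compact patch.\par
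We replace the patch by a cube of $su$-paths that is non-degenerate in the sense of Lebesgue's covering theorem, and whose dimension is maximal in the class. Translating it along a small path cannot produce one more dimension. This traps the class in a compact family of paths, so the class is locally compact (Section \ref{section.key}).\par
Bunching provides maps that carry a center disc at one point of the class to a disc at any other point, and preserve the class up to an error of order higher than $r$ (Section \ref{section.holonomy}). This is an approximate form of homogeneity. Locally compact sets that are exactly homogeneous under diffeomorphisms are submanifolds, by Repov\v s, Skopenkov and \v S\v cepin \cite{rss} in the $C^1$ case and Wilkinson \cite{wilkinson2013} in the $C^r$ case. In Section \ref{section.smooth} we reach the same conclusion from the approximate property. A blow-up argument in the style of Simon \cite{simon} takes the place of Journ\'e's lemma \cite{journe}.\par
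Once a class is known to be a manifold, the trapping property shows that a compact family of $su$-paths covers a piece of it with degree one. This persists at nearby points, and gives the semicontinuity and the laminations (Section \ref{section.lamination}). Theorem \ref{teo.sharp} is proved in Section \ref{section.example}.

\section{Preliminaries}
We write $m=\dim M$. The letter $C$ denotes constants that may change from line to line.

\begin{definition}[Partial hyperbolicity and bunching]\label{def.bunching}
A diffeomorphism $f$ is {\em partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles, a Riemannian metric, and positive continuous functions $\nu,\hat\nu<1$ and $\gamma,\hat\gamma$ such that
$$\|Df v^s\|<\nu<\gamma<\|Df v^c\|<\hat\gamma^{-1}<\hat\nu^{-1}<\|Df v^u\|$$
at each point, for all unit vectors $v^\sigma\in E^\sigma$. It is {\em $r$-bunched} \cite{wilkinson2013} if these data can be chosen with
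$$\nu<\gamma^r,\qquad \hat\nu<\hat\gamma^r,\qquad \nu<\gamma\hat\gamma^r,\qquad \hat\nu<\hat\gamma\gamma^r.$$
\end{definition}

The four functions can be taken smooth. The $r$-bunching condition is $C^1$-open, is symmetric under $f\mapsto f^{-1}$, and implies $1$-bunching. The local leaves of $W^s$ and $W^u$ are uniformly as smooth as $f$. In the $C^1$ topology they depend continuously on the point and on $f$ \cite{hps}.\par
We parametrize $su$-paths by flows. In a small chart, the local leaves of $W^\sigma$ are graphs over some coordinates $v_1,\dots,v_{\dim E^\sigma}$. Lift $\partial/\partial v_i$ to these graphs and multiply it by a smooth bump function. The resulting field is Lipschitz along each leaf. Integrating it leaf by leaf gives a continuous flow on $M$, which depends continuously on $f$. Use finitely many charts, so that the interiors of the sets where the bump functions equal one cover $M$. We obtain flows $\varphi^1,\dots,\varphi^L$, and the orbits of the group they generate are the accessibility classes. We take the charts small enough for Section \ref{section.holonomy} to apply to the legs traced by these flows.\par
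The following notions make sense for any continuous flows $\varphi^1,\dots,\varphi^L$ on a metrizable topological manifold $Z$. Extend the indices periodically. A {\em word} is a vector $t\in\R^l$, with $l$ a multiple of $L$, and
$$G_t=\varphi^1_{t_1}\circ\dots\circ\varphi^l_{t_l}.$$
We include $\R^l$ in $\R^{l+L}$ by appending zeros. Both $G_tG_{t'}$ and $G_t^{-1}$ are given by words that depend linearly on $t,t'$. Compact sets and continuous families of words are always understood to lie in a single $\R^l$.

\begin{definition}[Intrinsic topology]
A map from a cube to $Z$ is {\em admissible} if it has the form $q\mapsto G_{a(q)}z$, with $a$ a continuous family of words. Let $O$ be an orbit. For $y\in O$ and an open set $V\ni y$ of $Z$, consider the set of points joined to $y$ by admissible paths in $V$. These sets are a basis of the {\em intrinsic topology} of $O$.
\end{definition}

Concatenations of admissible paths are admissible, and so are their images under each $G_t$. It follows that the inclusion $O\to Z$ and the actions $\R^l\times O\to O$ are continuous, and that any two points of a connected open subset of $O$ are joined in it by an admissible path. Every $su$-path is admissible, as one sees by cutting it into short arcs. Similar deformations of $su$-paths are used in \cite{av}. Orbits will always carry the intrinsic topology.

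\begin{theorem}\label{teo.key}
Let $O\subset Z$ be an orbit and $z\in O$.
\begin{enumerate}
\item There are a neighborhood $U$ of $z$ in $Z$ and a compact set of words $\cB$ such that $\sigma(1)\in G_\cB\,\sigma(0)$ for every admissible path $\sigma:[0,1]\to U\cap O$.
\item Suppose that $O$ is a topological $d$-manifold, and let $N\subset O$ be a neighborhood of $z$. Then some $\R^l$ contains a singular chain whose image under $t\mapsto G_tz$ lies in $N$ and represents a generator of $H_d(O,O\setminus\{z\})$.
\end{enumerate}
\end{theorem}

The proof is in Section \ref{section.key}, and does not depend on the sections before it. Item (1) contains Theorem \ref{teo.bounded}. It also shows that $G_\cB z$ is a compact neighborhood of $z$. So $O$ is locally compact. Being a countable union of compact metrizable sets, it is second countable.\par
A {\em plaque} is an open, relatively compact subset of $O$. On a plaque the intrinsic and ambient topologies agree, so plaques are locally closed in $Z$. The next lemma is an argument of Effros \cite{effros}.

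\begin{lemma}\label{lemma.effros}
If $z_j\to z$ in $O$, there are bounded sequences of words $t_j,t_j'$ such that $t_j-t_j'\to0$ and $z_j=G_{t_j'}^{-1}G_{t_j}z$ for large $j$.
\end{lemma}
\begin{proof}
Given $\eta>0$, cover $\cB$ by finitely many closed balls of radius $\eta$. For one of them, $B$, the compact set $G_Bz$ has an interior point $G_{t'}z$, with $t'\in B$. Then $G_{t'}^{-1}G_Bz$ is a neighborhood of $z$. Now let $\eta\to0$.
\end{proof}

\section{Holonomies of center discs}\label{section.holonomy}
In Sections \ref{section.holonomy} to \ref{section.lamination}, $f$ is as in Theorem \ref{teo.main}. Choose a smooth function $\Gamma>\max(1,\hat\gamma^{-1})$ and a number $\rho=r+\alpha$, with $0<\alpha<1$, such that
\begin{equation}\label{eq.rates}
\nu^{1-\alpha}\Gamma^\rho<\gamma,\qquad \hat\nu\,\Gamma^\rho<1.
\end{equation}
Take $\alpha$ so small that the analogous choice can be made for $f^{-1}$. Given $x$, write $\nu_n=\nu(x)\cdots\nu(f^{n-1}x)$, and define $\gamma_n$ and $\Gamma_n$ in the same way.\par
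We need a version of the fake foliations of \cite{bw,wilkinson2013}. We include the proof because the exponent $\rho>r$ is essential for us.

\begin{lemma}\label{lemma.fake}
For each $x\in M$ there is an embedding $\Phi_x(w,v)$ into $M$, defined for $w\in E^c_x$ and $v\in E^s_x$ in balls of uniform radius, with uniformly bounded $C^\rho$ norm, such that:
\begin{enumerate}
\item $\Phi_x(0,0)=x$, $D\Phi_x(0,0)$ is the inclusion, and $\Phi_x(0,\cdot)$ parametrizes a neighborhood of $x$ in $W^s(x)$;
\item $\dist\big(\Phi_x(w,v'),W^s_{loc}(\Phi_x(w,v))\big)\leq C|w|^\rho$ for all $w,v,v'$;
\item if $\xi\in E^c_x$ and $\xi'=\partial_w\Phi_x(0,v)\xi$, then $|Df^n\xi'-Df^n\xi|\leq C\nu_n\Gamma_n|\xi|$ for $n\geq0$, in exponential coordinates at $f^nx$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use exponential charts along the orbit of $x$, magnified by a large constant, with the maximum of the norms of the three components. After a cut-off, $f$ becomes a sequence of maps $F_n$ of $\R^m$. They represent $f$ on the unit ball, and are as $C^{r+1}$-close as we wish to the block diagonal maps $L_n=Df(f^nx)$.\par
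We use the following linear estimate. Let $E'\oplus E''$ be either $(E^s\oplus E^c)\oplus E^u$ or $E^s\oplus(E^c\oplus E^u)$. Let $\mu_n>0$ be weights with $\mu_0=1$, whose ratios $\mu_{n+1}/\mu_n$ stay uniformly above the norm of $L_n|E'$ and uniformly below the conorm of $L_n|E''$. Suppose that $y_{n+1}=(L_n+B_n)y_n+b_n$ for $0\leq n<N$, with $B_n$ small and $y_N''=0$. Then
\begin{equation}\label{eq.linear}
\max_n|y_n|/\mu_n\leq C\big(|y_0'|+\max_n|b_n|/\mu_n\big),
\end{equation}
with $C$ independent of $N$. To see it, sum the $E'$ component forward and the $E''$ component backward, and absorb the terms $B_ny_n$.\par
By the contraction principle, the problems
\begin{align*}
z_{n+1}&=F_n(z_n), & z_0^s&=0,\quad z_0^c=w, & z_N^u&=0,\\
\Delta_{n+1}&=F_n(z_n+\Delta_n)-F_n(z_n), & \Delta_0^s&=v, & \Delta_N^{cu}&=0
\end{align*}
have unique solutions. They are $C^{r+1}$ in $(w,v)$, and $|z_n|\leq C\Gamma_n|w|$, $|\Delta_n|\leq C\nu_n|v|$. We claim that for $|v|\leq1$ and $1\leq i\leq r$,
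\begin{equation}\label{eq.derivatives}
\begin{aligned}
|D^iz_n|&\leq C\Gamma_n^i, & [D^rz_n]_\alpha&\leq C\Gamma_n^\rho,\\
|D^i\Delta_n|&\leq C\nu_n\Gamma_n^i,\qquad & [D^r\Delta_n]_\alpha&\leq C\nu_n^{1-\alpha}\Gamma_n^\rho,
\end{aligned}
\end{equation}
where $[\,\cdot\,]_\alpha$ is the H\"older seminorm. By (\ref{eq.rates}), the bounds in the first line are allowed as weights for the first splitting, and those in the second line for the second splitting.\par
Differentiate the equations $i$ times and argue by induction on $i$. The derivative of order $i$ solves a linear equation as above. For $z_n$, the forcing $b_n$ is a sum of products of lower derivatives, of total order $i$, so it is $O(\Gamma_n^i)$. For $\Delta_n$, each term of $b_n$ contains either a lower derivative of $\Delta_n$, or a coefficient
$$D^jF_n(z_n+\Delta_n)-D^jF_n(z_n)=O(\nu_n),\qquad j\leq r.$$
So $b_n=O(\nu_n\Gamma_n^i)$, and (\ref{eq.linear}) gives the left column of (\ref{eq.derivatives}). For the right column, subtract the equations of order $r$ at two values of $(w,v)$. The displayed coefficient is $O(\nu_n)$ and has Lipschitz constant $O(\Gamma_n)$, so its H\"older seminorm is $O(\nu_n^{1-\alpha}\Gamma_n^\alpha)$. The seminorm of every other factor is at most $C\Gamma_n^\alpha$ times the bound already used for it. Hence (\ref{eq.linear}) applies again.\par
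Let $N\to\infty$ along a subsequence, and put $\Phi_x=z_0+\Delta_0$, restricted to $|w|,|v|\leq c$ for a small constant $c$. Items (1) and (3) follow from the estimates.\par
For (2), take $w\neq0$, and let $N$ now be the last time with $\Gamma_N|w|\leq c$. Let $y$ be the point of $W^s_{loc}(\Phi_x(w,v))$ with stable coordinate $v'$. Until time $N$, the orbits of $y$, $\Phi_x(w,v)$ and $\Phi_x(w,v')$ stay in the unit ball, and they are $O(\nu_n)$ apart at time $n$. The difference $y-\Phi_x(w,v')$ has no stable component. So it stays in the center-unstable cone and grows at least like $\gamma_n$. Its initial size is therefore at most $C\nu_N/\gamma_N\leq C\Gamma_N^{-\rho}\leq C|w|^\rho$.
\end{proof}

Call $S^s_x$ the image of $\Phi_x$. The sets $\Phi_x(w,\cdot)$ are its {\em fake leaves}, and $D_x=\Phi_x(\cdot,0)$ is the {\em center disc} of $x$. Using $f^{-1}$ we define $S^u_x$ and its fake leaves.\par
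Let $y=\Phi_x(0,v)$. By (3), $\xi'$ has no unstable component, so $T_yS^s_x=E^s_y\oplus E^c_y$. Call $H_{xy}\xi$ the center component of $\xi'$. It also satisfies the inequality in (3). It is the only vector of $E^c_y$ that does so for some $C$, because $\nu_n\Gamma_n=o(\gamma_n)$. This characterization shows that the {\em linear holonomy} $H_{xy}:E^c_x\to E^c_y$ is continuous in $(x,y)$. The products $\nu_n,\gamma_n,\Gamma_n$ are comparable along a local stable leaf, so it also shows that $H_{yz}H_{xy}=H_{xz}$. The same holds for unstable leaves. Thus the flows $\varphi^i$ lift to continuous flows on the frame bundle of $E^c$. We write $H_t(x):E^c_x\to E^c_{G_tx}$ for the linear holonomy along a word $t$.

\begin{lemma}\label{lemma.transport}
Let $X$ be an accessibility class. Let $x$ range over a compact subset of $X$, and $t$ over a compact set of words. There are embeddings $h$ of a uniform neighborhood of $x$ in $D_x$ into $M$, bounded in $C^\rho$, such that $h(x)=G_tx$ and $Dh(x)=H_t(x)$. For each $z$ in the domain there is $z'\in AC(z)$ with
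$$d(z',h(z))\leq Cd(z,x)^\rho.$$
If $z\in X$ is intrinsically close to $x$, then $z'$ is intrinsically close to $G_tx$, uniformly in $x$ and $t$.
\end{lemma}
\begin{proof}
The word gives an $su$-path with corners $x=x_0,\dots,x_l=G_tx$. Adding trivial legs, assume that the types alternate and that the first leg is stable. Let $S_i$ be $S^s_{x_i}$ for even $i$, and $S^u_{x_i}$ for odd $i$. Put $h_0(z)=z$. Let $h_{i+1}(z)$ be the point near $x_{i+1}$ where the fake leaf of $S_i$ through $h_i(z)$ meets $S_{i+1}$. The intersection is uniformly transverse, so the $h_i$ are bounded in $C^\rho$. The tangent spaces of $S_i$ and $S_{i+1}$ at $x_{i+1}$ meet along $E^c$. Hence $Dh_{i+1}(x)=H_{x_ix_{i+1}}Dh_i(x)$. Take $h=h_l$.\par
Put $z_0=z$, and let $z_{i+1}$ be the point near $x_{i+1}$ where the true local leaf of $z_i$ meets $S_{i+1}$. Write $\eps=d(z,x)$, and suppose that $d(z_i,h_i(z))=O(\eps^\rho)$. Both points lie on $S_i$, so their fake leaves are $O(\eps^\rho)$ apart. By Lemma \ref{lemma.fake}(2), the fake leaf of $z_i$ is within $O(\eps^\rho)$ of its true leaf. By transversality, $d(z_{i+1},h_{i+1}(z))=O(\eps^\rho)$. Take $z'=z_l$.\par
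Finally, $z_{i+1}$ is obtained from $z_i$ by the flow map that takes $x_i$ to $x_{i+1}$, followed by a very short leg. The last assertion thus follows from the continuity of the action on $X$.
\end{proof}

\begin{corollary}\label{cor.homogeneous}
Let $P$ be a plaque of an accessibility class, and let $x_j,x_j'\in P$ converge to $x_*\in P$. For large $j$ there are embeddings $h_j$ of uniform neighborhoods of $x_j$ in $D_{x_j}$, bounded in $C^\rho$, such that $h_j(x_j)=x_j'$, $Dh_j(x_j)$ tends to the identity of $E^c_{x_*}$, and
$$\dist(h_j(z),P)\leq Cd(z,x_j)^\rho\qquad\text{for all $z\in P$ in the domain.}$$
\end{corollary}
\begin{proof}
Go from $x_j$ to $x_*$, and from there to $x_j'$, by the words of Lemma \ref{lemma.effros}. They are bounded, and their linear holonomies tend to the identity. Apply Lemma \ref{lemma.transport}.
\end{proof}

\section{Accessibility classes are smooth manifolds}\label{section.smooth}
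We prove item (1) of Theorem \ref{teo.main} by showing that every plaque $P$ is a $C^\rho$ submanifold. The problem is local, so we work in a smooth chart.

\subsection{Plaques are $C^1$}
Fix $x_*\in P$. Let $V$ be the set of all limits of $(z_j-x_j)/\eps_j$, where $\eps_j\downarrow0$ and $x_j,z_j\in P$ tend to $x_*$. It is a closed symmetric cone, and it contains $E^s$ and $E^u$. Here all bundles are taken at $x_*$.

\begin{lemma}\label{lemma.cone}
Let $w\in V$ and $\eta>0$. If $y\in P$ is close enough to $x_*$ and $\delta>0$ is small enough, then $\dist(y+\delta w,P)\leq\eta\delta$.
\end{lemma}
\begin{proof}
Write $w=\lim(z_j-x_j)/\eps_j$. From $z_j$, follow a stable and an unstable leg with coordinates $\xi\in E^s$ and $\zeta\in E^u$ of size $O(\eps_j)$. The endpoint lies in $P$, depends continuously on $(\xi,\zeta)$, and equals $z_j+\xi+\zeta+o(\eps_j)$. At this scale $D_{x_j}$ is a graph over $E^c$ with slope $o(1)$. By Brouwer's theorem, one of these endpoints lies on $D_{x_j}$. It equals $x_j+\eps_jw^c+o(\eps_j)$.\par
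Let $y_j\to x_*$ be any sequence in $P$. Corollary \ref{cor.homogeneous} gives a point $y_j+\eps_jw^c+o(\eps_j)$ of $P$. Two more legs lead to a point $y_j+\eps_jw+o(\eps_j)$ of $P$. The same holds along any subsequence. Hence there is a neighborhood of $x_*$ in $P$ on which $\dist(y+\eps_jw,P)<\eta\eps_j/2$ for all large $j$. Choose $\eps_j$ much smaller than $\delta$, and apply this $\lfloor\delta/\eps_j\rfloor$ times.
\end{proof}

By the lemma, $V$ is closed under addition. So it is a subspace, of the form $E^s\oplus F\oplus E^u$ with $F\subset E^c$. By compactness, the lemma holds uniformly for unit vectors $w\in V$.\par
Let $\pi$ be the orthogonal projection onto $V$, and let $P_0$ be a small compact neighborhood of $x_*$ in $P$. By the definition of $V$, the set $P_0$ is a Lipschitz graph over $\pi(P_0)$. Given $a\in V$ near $\pi(x_*)$, choose $y\in P_0$ minimizing $|\pi(y)-a|$. Then $y$ is near $x_*$. If $\pi(y)\neq a$, the lemma provides a point of $P_0$ that does better. So $\pi(P_0)$ is a neighborhood of $\pi(x_*)$.\par
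Thus $P$ is locally the graph of a Lipschitz function on an open set. The same argument applies at each nearby point. There the limits of secants form a subspace, which has the dimension of the graph. This means that the function is strictly differentiable at every point, so it is $C^1$.\par
We write $T_xAC(x)=E^s_x\oplus F_x\oplus E^u_x$. Applying Lemma \ref{lemma.transport} to the points of $P\cap D_x$ gives
\begin{equation}\label{eq.invariant}
H_t(x)F_x=F_{G_tx}.
\end{equation}

\subsection{Plaques are $C^\rho$}
We show by induction on $k=1,\dots,r$ that $P$ is $C^\beta$ whenever $k<\beta<k+1$ and $\beta\leq\rho$. So we know that $P$ is $C^1$, and that it is $C^{\beta'}$ for all $\beta'<k$.\par
Write a piece of $P$ as the graph of a function $u$, defined near a closed ball $B\subset\R^d$. Let $\omega(a,\delta)$ be the uniform distance on $B(a,\delta)$ from $u$ to the polynomials of degree at most $k$. We recall Campanato's criterion \cite{campanato}. If $b\in(0,k+1)$ is not an integer, a bounded function with $\omega(a,\delta)\leq C\delta^b$ on all small balls is locally $C^b$, with uniform bounds.\par
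Suppose that $u$ is not locally $C^\beta$ in the interior of $B$. Put $\ell(a)=\dist(a,\partial B)$, and for $\eta>0$ consider
$$\sup_{0<\delta\leq\ell(a)}\frac{\omega(a,\delta)}{(\delta/\ell(a))^\beta+\eta\,(\delta/\ell(a))^{1/2}}.$$
This is finite, since $u$ is Lipschitz, and it tends to infinity as $\eta\to0$. For $\eta=1/j$, choose $(a_j,\eps_j)$ attaining half of the supremum, and put $\omega_j=\omega(a_j,\eps_j)$. Then $\eps_j/\ell(a_j)\to0$ and $\eps_j^\beta=o(\omega_j)$. Moreover,
$$\omega(a,\lambda\eps_j)\leq C\max(\lambda^\beta,\lambda^{1/2})\,\omega_j\qquad\text{if }|a-a_j|,\ \lambda\eps_j\leq\ell(a_j)/2.$$
Let $p_j$ be a best polynomial on $B(a_j,\eps_j)$, and put
$$U_j(v)=\omega_j^{-1}(u-p_j)(a_j+\eps_jv).$$
Comparing best polynomials on dyadic balls, and using $\beta>k$, we get $|U_j(v)|\leq C(1+|v|)^\beta$ on balls that exhaust $\R^d$. By the criterion with $b=1/2$, the $U_j$ are locally equicontinuous. Pass to a subsequence such that $U_j\to U$ locally uniformly and $(a_j,u(a_j))\to x_*\in P$. Then
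\begin{equation}\label{eq.U}
|U(v)|\leq C(1+|v|)^\beta,\quad\text{and $U$ is not a polynomial of degree $\leq k$.}
\end{equation}
We shall prove that $U$ is a polynomial. Since $\beta<k+1$, this contradicts (\ref{eq.U}).\par
Put $\tau_j=\omega_j/\eps_j$ and $s_j=\eps_j^{(\beta-1)/k}\geq\eps_j$. Then $\tau_j\to0$ and $s_j^k=o(\tau_j)$. Say that a sequence of functions $u_j$, vanishing at $0$, has {\em profile} $U$ if, locally uniformly,
$$\eps_j^{-1}u_j(\eps_jv)=q_j(v)+\tau_j\big(U(v)+o(1)\big).$$
Here the $q_j$ are polynomials of degree at most $k$, whose linear parts converge, and whose parts of degree $i\geq2$ are $O(s_j^{i-1})$.\par
Let $x_j(v)$ be the point of $P$ over $a_j+\eps_jv$. The functions with graphs $P-x_j(v)$ have profile $U(v+\cdot)$. Only the bound on the coefficients needs checking, and only for $k\geq2$. On $B(a_j,\eps_j)$, the polynomial $p_j$ is within $O(\eps_j^{\beta'})$ of the Taylor polynomial of $u$ of degree $k-1$. It suffices to take $\beta'<k$ so close to $k$ that $\eps_j^{\beta'-1}\leq s_j^{k-1}$.

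\begin{lemma}\label{lemma.profile}
Let $u_j$ have profile $U$, and let $T$ be the graph of the limit of the linear parts. Let $\Psi_j$ be local diffeomorphisms fixing $0$ and bounded in $C^\rho$. Suppose that $D\Psi_j(0)\to A$, where $A$ is invertible and $AT$ is a graph. Then the functions with graphs $\Psi_j(\operatorname{graph}u_j)$ have profile $A''\circ U\circ A'$. The linear isomorphisms $A',A''$ depend only on $A$ and $T$, and are identities if $A$ is.
\end{lemma}
\begin{proof}
On bounded sets, the maps $\eps_j^{-1}\Psi_j(\eps_j\,\cdot)$ converge to $A$ in $C^1$. They differ from their Taylor polynomials $Q_j$ of degree $k$ by $O(\eps_j^{\beta-1})=o(\tau_j)$. The polynomials $s_jQ_j(\cdot/s_j)$ and $s_jq_j(\cdot/s_j)$ have bounded coefficients. By the implicit function theorem, near $0$ the first one sends the graph of the second one to a graph with bounded $C^{k+1}$ norm. Apply Taylor's formula and undo the scaling by $s_j$. On bounded sets, $Q_j(\operatorname{graph}q_j)$ is then within $O(s_j^k)=o(\tau_j)$ of the graph of a polynomial of the required form. Adding the term $\tau_j(U(v)+o(1))$ moves the image point by $\tau_jA(0,U(v))+o(\tau_j)$. As $U$ is continuous, the lemma follows.
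\end{proof}

Write $E^c=F\oplus F'$ at $x_*$. Using the lemma with a fixed linear map, we may assume that our functions go from $E^s\oplus F\oplus E^u$ to $F'$.\par
Fix $v$. The local stable leaves of the points $x_j(v)$ are uniformly $C^\rho$. So we can straighten them onto $E^s$ by charts centered at $x_j(v)$, bounded in $C^\rho$, whose derivatives there tend to the identity. In these charts $P$ is the graph of a function that vanishes on $E^s$. By Lemma \ref{lemma.profile}, $U(v+\cdot)$ is a polynomial of degree at most $k$ on $E^s$. The same holds on $E^u$.\par
Now fix $v,v'$, and apply Corollary \ref{cor.homogeneous} to $x_j(v)$ and $x_j(v')$. Let $\iota_j$ parametrize $D_{x_j(v)}$ as a graph over $E^c$, with $\iota_j(0)=x_j(v)$. Use as charts the inverses of
$$(w,w')\mapsto\iota_j(w)+w'\qquad\text{and}\qquad(w,w')\mapsto h_j(\iota_j(w))+w',$$
where $w\in E^c$ and $w'\in E^s\oplus E^u$. In them, $P$ is the graph of functions $u_j$ and $u_j'$, with profiles $U(v+\cdot)$ and $U(v'+\cdot)$. If $w\in F$, then $(w,u_j(w))\in E^c$ represents a point of $P\cap D_{x_j(v)}$. Hence for $|w|=O(\eps_j)$ we have
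$$|u_j(w)-u_j'(w)|=O(\eps_j^\rho)=o(\omega_j).$$
So $U(v+\cdot)-U(v'+\cdot)$ is a polynomial of degree at most $k$ on $F$. Taking $v'-v\in F$, we see that the differences of $U$ of order $k+2$ vanish along lines parallel to $F$.\par
Therefore the continuous function $U$ is a polynomial of degree at most $k+1$ in each coordinate separately. By interpolation it is a polynomial. This contradiction completes the induction, and proves item (1).

\section{Laminations by accessibility classes}\label{section.lamination}
Fix $x\in M$, and put $X=AC(x)$, $d=\dim X$ and $V=T_xX$. Choose a frame $e$ of $E^c_x$, and let $Y$ be its orbit under the lifted flows. Theorem \ref{teo.key} applies to $Y$.

\begin{lemma}
The projection $Y\to X$ is a locally trivial bundle whose fiber is a Lie group. In particular, $Y$ is a topological manifold.
\end{lemma}
\begin{proof}
The flows commute with the right action of matrices on frames. So $K=\{A:eA\in Y\}$ is a group acting freely on $Y$, and its orbits are the fibers. Give it the topology of the fiber $eK\subset Y$, which is locally compact. The projection is continuous, and it is open by Lemma \ref{lemma.effros}. Thus $X=Y/K$.\par
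Suppose that $y_j\to y$ in $Y$. By Theorem \ref{teo.key}(1), $y_j=G_{t_j}e$ for bounded words $t_j$. Then $y_jA_j=G_{t_j}(eA_j)$ for any $A_j\in K$. Passing to convergent subsequences of $t_j$, we see that $y_jA_j\to yA$ in $Y$ if and only if $A_j\to A$ in $K$. So $K$ is a topological group, the action is continuous, and so is the translation map $(y,yA)\mapsto A$.\par
A locally compact group with a faithful continuous linear representation is a Lie group \cite{mz}. A free action of a Lie group on a completely regular space, with continuous translation map, is locally trivial \cite{palais}.
\end{proof}

Work in a chart about $x$. Let $\pi:\R^m\to\R^d$ be a linear map that is injective on $V$, and let $\eta>0$. Take a plaque $P\ni x$ that $\pi$ maps diffeomorphically onto an open set. Shrinking $P$, take a neighborhood $N\cong P\times B'$ of $e=(x,0)$ in $Y$, with $B'$ a ball, all of whose frames are $\eta$-close to $e$.\par
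Theorem \ref{teo.key}(2) gives a chain $c$ of words, with compact support $\cC$, such that $G_\cC e\subset N$. Call $\kappa(t)$ the $B'$ coordinate of $G_te$. Then
\begin{equation}\label{eq.degree}
t\mapsto\big(\pi(G_tx),\kappa(t)\big)
\end{equation}
has degree $\pm1$ on $c$ over a product of balls $B_1\times B_2$ centered at $(\pi(x),0)$, and sends $\partial c$ outside its closure. Every map uniformly close to (\ref{eq.degree}) has the same two properties.

\begin{proof}[Proof of item (2) of Theorem \ref{teo.main}]
In (\ref{eq.degree}), keep $\kappa$, replace $x$ by $y$, and use the flows of $g$. We get that $\pi$ maps a subset of $AC_g(y)$ onto $B_1$. Since $g$ is $C^2$ and $1$-bunched, $AC_g(y)$ is a second countable $C^1$ manifold. Its dimension is therefore at least $d$.
\end{proof}

\begin{proof}[Proof of item (3) of Theorem \ref{teo.main}]
By item (2), $M_d$ is locally closed. Let $x_j\to x$ in $M_d$, put $X_j=AC(x_j)$, and suppose that $T_{x_j}X_j\to V'$. Choose $\pi$ injective on both $V$ and $V'$, and then $\eta$ small.\par
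By (\ref{eq.invariant}), for large $j$ the compact set $G_\cC x_j$ lies in an open set $W_j\subset X_j$ whose tangent planes are $C\eta$-close to $V'$. On $W_j$, the map $\pi$ is a local diffeomorphism. The map $t\mapsto(G_tx_j,\kappa(t))$ has on $c$ a locally constant degree over $(W_j\cap\pi^{-1}B_1)\times B_2$. These degrees add up to $\pm1$ along each fiber of $\pi\times\mathrm{id}$. So some component $W_j^0$ of $W_j\cap\pi^{-1}B_1$ has non-zero degree, and is contained in $G_\cC x_j$. Then $\pi:W_j^0\to B_1$ is proper, and hence a diffeomorphism.\par
The graphs $W_j^0$ accumulate only on $G_\cC x\subset P$, so they converge uniformly to a neighborhood of $x$ in $P$. Hence $V$ is $C\eta$-close to $V'$. Since $\eta$ is arbitrary, $V'=V$. This proves that the tangent planes are continuous on $M_d$.\par
We may now fix $\pi$, $\eta$ and $\cC$, independently of the sequence. Let $G_{t_j}x_j$, with $t_j\in\cC$, be the point of $W_j^0$ over $\pi(x)$. It tends to $x$. Take $\delta>0$ so small that $G_{t_j}B(x,\delta)$ lies over a fixed compact part of $B_1$ for large $j$. By equicontinuity, $\delta$ can be chosen independently of the sequence. Then $G_{t_j}$ sends the intrinsic component of $x_j$ in $X_j\cap B(x,\delta)$ into $W_j^0$. We conclude that, for every $y\in M_d$ close to $x$,
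\begin{equation}\label{eq.component}
\text{the component of $y$ in $AC(y)\cap B(x,\delta)$ lies in }G_\cC^{-1}G_\cC\,y.
\end{equation}
This component is thus relatively compact in $AC(y)$. After reducing $\delta$, its tangent planes are close to $V$. Lifting segments by $\pi$, we find in it a graph $P_y\ni y$ over a fixed ball about $\pi(x)$.\par
Two such graphs that meet are open in the same class, so they coincide. If $y_j\to y$, any limit of the $P_{y_j}$ is a Lipschitz graph through $y$. By (\ref{eq.component}) it lies in a compact subset of $AC(y)$. So it is intrinsically connected, and equals $P_y$. Hence the graphs $P_y$, with $y\in M_d$ near $x$ and $\pi(y)=\pi(x)$, form a lamination chart of $M_d$ at $x$.
\end{proof}

\section{The loss of one derivative}\label{section.example}
We prove Theorem \ref{teo.sharp}. Let $A$ be an automorphism of $\T^2$ with eigenvalues $\lambda^{\pm1}$, where $0<\lambda<1/2$. Choose $\Lambda>1$ such that
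\begin{equation}\label{eq.Lambda}
\lambda^{r-k}<\Lambda^r<\lambda^{-1}.
\end{equation}
Let $s$ be a smooth north-south map of the circle, with derivative close to $1$. Let $J$ be a closed interval with disjoint iterates, and $\vartheta_0$ an interior point of $J$. Take a smooth function $\tau$ on the circle with $|\tau|\leq\log\Lambda$, equal to $\log\Lambda$ on $s^nJ$ for $n\geq0$, and to $-\log\Lambda$ on $s^nJ$ for $n<0$. Let $\xi^t$ be the flow of a smooth field on the circle that equals $\theta\,\partial_\theta$ near $0$ and has derivative bounded by $1$.\par
Take two small disjoint closed discs $R,R'\subset\T^2$. Let $b,b'$ be smooth functions supported in $R\times J$ and $R'\times J$, neither of which vanishes identically at $\vartheta=\vartheta_0$. Define a smooth diffeomorphism of $\T^4$ by
$$g(x,\vartheta,\theta)=\big(Ax,\ s\vartheta,\ \xi^{\tau(\vartheta)}(\theta)+b'(Ax,s\vartheta)\big).$$
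On $X_0=\{\vartheta=\vartheta_0\}$, the function $\theta$ is constant along strong stable leaves, and $\theta-b'$ is constant along strong unstable leaves. So an $su$-rectangle of $A$ with exactly one corner $x$ in $R'$ lifts to a path that changes $\theta$ by $\pm b'(x,\vartheta_0)$. These values fill an interval, and therefore $X_0$ is an accessibility class of $g$.\par
Let $W\neq0$ be a smooth function supported in $[1,2]$. Put $\eps_N=(\lambda/\Lambda)^N$ and, for a large $N_0$,
$$U_N=b(x,\vartheta)\,W(\theta/\eps_N),\qquad u=\sum_{N\geq N_0}\eps_N^r\sum_{|n|\leq N}U_N\circ g^n.$$
The function $u$ is continuous, and
$$\phi:=u\circ g-u=\sum_{N\geq N_0}\eps_N^r\big(U_N\circ g^{N+1}-U_N\circ g^{-N}\big).$$
The term $b'$ vanishes along the orbits that meet $R\times J\times S^1$. Hence
\begin{align*}
U_N\circ g^{-N}&=b(A^{-N}x,s^{-N}\vartheta)\,W(\lambda^{-N}\theta),\\
U_N\circ g^{N+1}&=b(A^{N+1}x,s^{N+1}\vartheta)\,W(\Lambda^{-1}\lambda^{-N}\theta).
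\end{align*}
Both have $C^k$ norm $O(\lambda^{-kN})$. By (\ref{eq.Lambda}), the series for $\phi$ converges in $C^k$.\par
Define $f(z,y)=(g(z),y+\phi(z))$ on $\T^4\times S^1$. It is a $C^k$ skew product over $A$. Its derivative along the three-dimensional fibers is triangular, with diagonal entries $s'$, $\partial_\theta\xi^\tau$ and $1$. Rescaling the three circles makes the other entries as small as we wish. At each point, the rates along the fiber then lie in a small neighborhood of $[1,\Lambda]$ or of $[\Lambda^{-1},1]$. Since $\lambda\Lambda^r<1$, the map $f$ is partially hyperbolic and $r$-bunched.\par
The continuous function $y-u(z)$ is $f$-invariant, so it is constant on strong leaves. These leaves project onto those of $g$. Therefore the graph of $u$ over $X_0$ is an accessibility class of $f$. On $X_0$,
$$u=b(x,\vartheta_0)\sum_{N\geq N_0}\eps_N^r\,W(\theta/\eps_N),$$
and the terms have disjoint supports. This function is Lipschitz. Where $b\neq0$, its derivative $\partial_\theta^ru$ has no limit as $\theta\downarrow0$. So its graph is not a $C^r$ submanifold. \qed

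\section{Proof of Theorem \ref{teo.key}}\label{section.key}
In this section we only use that $\varphi^1,\dots,\varphi^L$ are continuous flows on $Z$. Write $I=[0,1]$.

\subsection{A maximal cube traps the orbit}
Call a continuous map $\psi:I^k\to Z$ {\em spread} if it is not constant on any continuum that meets two opposite faces. Hausdorff limits of continua are continua. So if $\psi$ is spread, there is $\eps>0$ such that
\begin{equation}\label{eq.spread}
\operatorname{diam}\psi(Q)\geq\eps\quad\text{for each continuum $Q$ meeting two opposite faces.}
\end{equation}
This forces $k\leq\dim Z$. Indeed, cover $\psi(I^k)$ by relatively open sets of diameter less than $\eps$, with each point in at most $\dim Z+1$ of them. The components of their preimages are open and path connected, and none meets two opposite faces. By Lebesgue's covering theorem \cite{hw}, some point of $I^k$ lies in $k+1$ of these components.\par
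Let $k$ be the largest dimension of a spread admissible cube in $O$. Write such a cube as $\psi(q)=G_{a(q)}z$, and take $\eps$ as in (\ref{eq.spread}). Choose an open neighborhood $U$ of $z$ in $Z$ such that $d(G_{a(q)}y,\psi(q))<\eps/3$ for all $y\in U$ and $q\in I^k$.

\begin{lemma}\label{lemma.trap}
For each admissible path $\sigma:I\to U\cap O$, there is a continuum in $I^k\times I$, meeting $I^k\times\{0\}$ and $I^k\times\{1\}$, on which $(q,\tau)\mapsto G_{a(q)}\sigma(\tau)$ is constant.
\end{lemma}
\begin{proof}
This map is an admissible $(k+1)$-cube in $O$, so it is constant on a continuum that meets two opposite faces. The projection $Q\subset I^k$ of this continuum has $\operatorname{diam}\psi(Q)\leq2\eps/3$. By (\ref{eq.spread}), the two faces must be $\tau=0$ and $\tau=1$.
\end{proof}

In particular, $\sigma(1)=G_{a(q')}^{-1}G_{a(q)}\sigma(0)$ for some $q,q'\in I^k$. This proves item (1).

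\subsection{The orbit is a manifold}
Assume now that $O$ is a topological $d$-manifold. We use the flows to show that certain sheaves of local homology groups are locally constant, an idea that appears in Bredon's work on homology manifolds \cite{bredon}.

\begin{lemma}\label{lemma.covering}
Let $\pr:E\to O$ be a local homeomorphism, where $E$ is not assumed to be Hausdorff. If the flows $\varphi^i$ lift to continuous flows on $E$, then $\pr$ is a covering.
\end{lemma}
\begin{proof}
Let $\mathfrak s$ be a continuous section over a connected open set $V$, and let $\sigma(\tau)=G_{b(\tau)}y$ be an admissible path in $V$. The map $\tau\mapsto G_{b(\tau)}^{-1}\mathfrak s(\sigma(\tau))$ is continuous with values in a discrete fiber, so it is constant. Thus $\mathfrak s\circ\sigma$ is admissible in $E$, and is determined by its initial point. Any two points of $V$ are joined by such a path. Therefore two sections over $V$ are equal or disjoint, and $E$ is Hausdorff. It also follows that any two points of a connected open subset of $E$ are joined in it by an admissible path.\par
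Let $V\subset U\cap O$ be an open ball of $O$ about $z$, and $\tilde V$ a component of $\pr^{-1}V$. Fix $e\in\tilde V$, and let $\tilde\sigma$ be an admissible path in $\tilde V$ that starts at $e$. Apply Lemma \ref{lemma.trap} to $\pr\circ\,\tilde\sigma$. On the resulting continuum, $G_{a(q)}\tilde\sigma(\tau)$ takes values in one fiber, so it is constant. Hence $\tilde V$ lies in the compact set $\{G_{a(q')}^{-1}G_{a(q)}e:q,q'\in I^k\}$. Since $\tilde V$ is closed in $\pr^{-1}V$, the local homeomorphism $\tilde V\to V$ is proper. As $V$ is a ball, it is a homeomorphism. The same argument applies at every point of $O$.
\end{proof}

Let $p_l:\R^l\to O$ be the map $t\mapsto G_tz$. For open sets $A'\subset A$ and compact sets $K'\subset K$ in $O$, define, with integer coefficients,
$$\cH_j(A,A')=\varinjlim_lH_j(p_l^{-1}A,p_l^{-1}A'),\qquad h_j(K,K')=\cH_j(O\setminus K',O\setminus K).$$
Put $h_j(K)=h_j(K,\emptyset)$. These groups have restriction maps $h_j(K)\to h_j(K')$, excision, exact sequences of triples, and Mayer--Vietoris sequences
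$$h_{j+1}(K\cap K')\to h_j(K\cup K')\to h_j(K)\oplus h_j(K')\to h_j(K\cap K').$$
They are also {\em continuous}: since chains have compact support, $h_j(K)$ is the direct limit of the groups of the compact neighborhoods of $K$.\par
Let $E_j=\bigsqcup_yh_j(\{y\})$. Each class in $h_j(K)$ restricts to a section of $E_j$ over the interior of $K$. By continuity, these sections define a sheaf topology, for which $E_j\to O$ is a local homeomorphism.

\begin{lemma}
$E_j\to O$ is a covering.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma.covering}, it suffices to lift the flows. Let $\mathbf e_i$ be the basis vectors of $\R^L$. The map $T^i_s(t)=(s\mathbf e_i,t)$ satisfies $p_{l+L}T^i_s=\varphi^i_sp_l$. So it induces maps $h_j(K)\to h_j(\varphi^i_sK)$, and a map of $E_j$ over $\varphi^i_s$.\par
The shift $T^i_0$ is homotopic to the inclusion $\R^l\subset\R^{l+L}$ through maps that preserve $G_t$. Indeed, transfer each coordinate linearly to the position $L$ places later, starting with the last one. In the same way, $T^i_sT^i_{s'}$ is homotopic to $T^i_{s+s'}T^i_0$. So the induced maps form a flow on $E_j$.\par
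To see that this flow is continuous, take $c\in h_j(K)$ and a compact set $K'$ in the interior of $\varphi^i_{s_0}K$. By homotopy invariance, the restriction of $(T^i_s)_*c$ to $K'$ does not depend on $s$ near $s_0$. So for these $s$, the flow locally sends the section defined by $c$ into one fixed section.
\end{proof}

Take a chart of $O$ with image $\R^d$. Over it, $E_j$ is trivial. Let $A_j$ be its group of continuous sections. For a connected compact set $K$ in the chart, restriction to points defines a homomorphism $h_j(K)\to A_j$, compatible with restrictions. Call $K$ a {\em cell} if a homeomorphism of $\R^d$ takes it to a product of compact intervals, possibly degenerate.

\begin{lemma}\label{lemma.cell}
If $K$ is a cell, then $h_j(K)\to A_j$ is an isomorphism for all $j$.
\end{lemma}
\begin{proof}
We use induction on $\dim K$. The case of a point is clear. Changing the chart, write $K=I\times K'$. The lemma holds for each wall $\{\tau\}\times K'$.\par
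An element of $A_j$ comes from a class on each wall and, by continuity, from a class on a neighborhood of that wall. So it comes from a class on each slab of a fine subdivision of $I$. Adjacent classes agree on their common wall, and Mayer--Vietoris glues them. This proves surjectivity, for all $j$ and all slabs.\par
Consequently $h_{j+1}$ of a slab maps onto $h_{j+1}$ of each of its walls. By Mayer--Vietoris, a class that vanishes on two adjacent slabs then vanishes on their union. A class with zero image in $A_j$ vanishes on all walls. By continuity it vanishes on each slab of a fine subdivision, so it is zero.
\end{proof}

Let $D^d$ be the closed unit ball of the chart, and let $S^0\subset\dots\subset S^{d-1}$ be the standard spheres, with $S^{-1}=\emptyset$. For $i<d$, let $D^i$ and $D^i_-$ be the two closed hemispheres of $S^i$. They are cells. Choose the chart so that $D^0=\{z\}$. By Lemma \ref{lemma.cell}, $h_*(D^i,D^{i-1}_-)=0$ for $1\leq i\leq d$. Excision and the sequence of the triple $(D^i,S^{i-1},D^{i-1}_-)$ give
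$$h_{j+1}(D^{i-1},S^{i-2})\cong h_{j+1}(S^{i-1},D^{i-1}_-)\cong h_j(D^i,S^{i-1}).$$
Composing these isomorphisms, we get
$$h_d(\{z\})\cong h_0(D^d,S^{d-1})=\cH_0(\operatorname{int}D^d,\emptyset).$$
In ordinary homology, the same steps give $H_d(O,O\setminus\{z\})\cong H_0(\operatorname{int}D^d)$. All the steps commute with the maps induced by the $p_l$. In degree zero that map is onto, because $p_l^{-1}(\operatorname{int}D^d)\neq\emptyset$ for large $l$. So $h_d(\{z\})\to H_d(O,O\setminus\{z\})$ is onto. By excision, a class that maps to a generator is represented by a chain in $p_l^{-1}N$. This proves item (2), and with it Theorem \ref{teo.key}. \qed

\end{document}
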